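# Quasi-periodic solutions to nonlinear wave equations with an arbitrary analytic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small smooth time quasi-periodic solutions, with any number of frequencies, to $u_{tt}-\Delta u+V(x)u+u^{p+1}+\dots=0$, $p$ even, on every flat torus and for every analytic $V$ with $-\Delta+V>0$. There is no external parameter, no smoothing of the nonlinear term, and no non-resonance condition on the spectrum.

**Contents**

1. Introduction and statement of the Theorem
2. The good wave vectors
3. Extraction of parameters
4. The first step – local inverses at the initial scales
5. The $\theta$ estimates
6. Proof of the Theorem

## 1. Introduction and statement of the Theorem

Let $\mathbb T^d$, $d\ge1$, be a flat torus, rational or not. Let $\Gamma\subset\mathbb R^d$ be the lattice of those $j$ for which $e^{{\rm i}j\cdot x}$ is a function on $\mathbb T^d$. This paper concerns real solutions of
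$$u_{tt}-\Delta u+V(x)u+g(x,u)=0,\qquad g(x,u)=\beta(x)u^{p+1}+O(u^{p+2}).\tag{1.1}$$
Here $p\ge2$ is even, $V$ is real analytic on $\mathbb T^d$, and $g$ is real analytic near $\mathbb T^d\times\{0\}$. We write $\bar V,\bar\beta$ for the means of $V,\beta$.

KAM constructions for (1.1) usually start from finitely many eigenfunctions of $-\Delta+V$ and impose infinitely many non-resonance conditions on the eigenvalues. For a given $V$ these conditions can rarely be checked. They may also be false, since the eigenvalues can be multiple, rationally dependent or Liouville. We start instead from plane waves of high frequency, and need no such conditions.

### 1.1 Statement of the Theorem

We look for solutions
$$u(t,x)=U(\omega_1t+j_1\cdot x,\dots,\omega_bt+j_b\cdot x;\,x),\tag{1.2}$$
where $j_i\in\Gamma$ and $U(\varphi;x)$ is a function on $(\mathbb R/2\pi\mathbb Z)^b\times\mathbb T^d$.

**Theorem.** *Assume that*

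*(a) $0$ is not an eigenvalue of $-\Delta+V$, and $\bar V\ne0$;*

*(b) $\bar\beta\neq0$, and $\beta$ is constant if $d\ge4$.*

*Let $b\ge2$. There is an open neighbourhood $\mathcal O$ of $(1,\dots,1)\in\mathbb R^b$ with the following property. For every small $\delta>0$ there are $j_1,\dots,j_b\in\Gamma$ with $|j_i|=\delta^{-o(1)}$, a diffeomorphism $a\mapsto\omega(a)$ of $\mathcal O$ onto its image, and a set $\mathcal G_\delta\subset\mathcal O$ with*
$$\operatorname{meas}(\mathcal O\setminus\mathcal G_\delta)\to0\qquad(\delta\to0).$$
*For $a\in\mathcal G_\delta$ the vector $\omega(a)$ is Diophantine, and (1.1) has a real $C^\infty$ solution (1.2) with*
$$\omega_i^2=|j_i|^2+\bar V+o(1),\qquad \Big\|U-\delta\sum_{i=1}^ba_i\cos\varphi_i\Big\|_{C^r}=o(\delta)\quad\text{for every }r.$$

Condition (a) holds whenever $-\Delta+V>0$, as one sees by testing on constants. The solutions are dense in invariant tori of dimension $b$, and have size $\delta^{1-o(1)}$ in every $C^r$.

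**Corollary.** *On every flat torus, for every analytic $V$ with $-\Delta+V>0$ and every even $p\geq2$, the zero solution of $u_{tt}-\Delta u+Vu\pm u^{p+1}=0$ is a $C^\infty$ limit of quasi-periodic solutions with any prescribed number $b\ge2$ of frequencies. This includes the Klein-Gordon equation with any positive mass.*

*Remark.* The wave vectors are large and depend on $\delta$. We do not claim that prescribed linear modes persist. Nor do we prove analyticity or linear stability of the tori. The restriction on $\beta$ for $d\geq4$ is used once, at the end of sect. 4.3.

### 1.2 About the intermediate scales

Our starting point is the work of W.-M. Wang [W1]. It treats $V=1$ on the standard torus, for large $b$ and with a smoothing convolution in the nonlinear term.

The smoothing is there for the following reason. Bourgain's separation lemma for the singular sites [B2, Lemma 20.14] requires an excision in $\omega$. As $\omega$ moves only by $O(\delta^p)$, this gives separation only at scales beyond a power of $1/\delta$. Arithmetic gives separation at very small scales. Separation at the scales in between is left open in [W1].

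We use no separation at these scales. Separation in balls of radius $|\log\delta|^C$, combined with Cartan's estimate, gives exceptional sets of measure $\exp(-|\log\delta|^3)$. This is small enough to pass in one step to balls whose radius is a large power of $1/\delta$.

### 1.3 Some background

In one dimension the theory goes back to Kuksin [K], Wayne [Way], Craig and Wayne [CW], and Pöschel [P]. Prescribed potentials on an interval, where the spectrum is simple and well separated, were treated by Yuan [Y]. Du and Yuan [DY] used high modes for the same purpose for NLS.

For $d\ge2$, Bourgain constructed periodic solutions [B1], and quasi-periodic solutions with a Fourier multiplier as parameter [B2]. Forced equations are treated in [BB1] and, on flat tori, in [BM]. A result for $V=1$ without smoothing was announced in [W0]; the version of [W1] cited here has the smoothing term.

The closest result is that of Berti and Bolle [BB2], for (1.1) with $p=2$ on the standard torus. They continue prescribed linear modes and allow $C^\infty$ data. They assume Diophantine, Melnikov and non-degeneracy conditions, which they prove for *generic* $(V,\beta)$. The Theorem answers their existence question for *every* analytic $V$ with $-\Delta+V>0$, under (b).

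Several ideas below are borrowed.

- Cartan's estimate and the semi-algebraic elimination of resonances come from [BG], [BGS] and [B2].
- Lemma 5.3 is a variant of the separation lemma of [B2]. As in [BM], its Diophantine condition is obtained by scaling $\omega$.
- The twist is evaluated at equal amplitudes, as in [W1].
- That most high plane waves are almost eigenfunctions of $-\Delta+V$ is classical [FKT]. It was used for stationary nonlinear waves in [KKS].

### 1.4 The role of the wave vectors

We know nothing about the fine spectrum of $-\Delta+V$ and use essentially only that it is real. Cartan's estimate asks for invertibility at a single *complex* value of the parameters. For this it is enough that $(n\cdot\omega)^2$ have a large imaginary part.

We take $|j_1|\ll\dots\ll|j_b|$. Then $(n\cdot\omega)^2$ moves with the amplitudes much faster than the nonlinear potential does, unless $n\cdot\omega$ is small or $n$ lies on a coordinate axis. The first case is covered by (a). In the second we raise one amplitude and lower the others. By symmetry this changes the frequencies and, to first order, does not change the mean potential.

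### 1.5 The nonlinear matrix equation

Put $\mathcal Z=\mathbb Z^b\times\Gamma$. For $z=(n,h)\in\mathcal Z$ let
$$|z|=|n|+|h|,\qquad \pi z=h+\sum n_ij_i.$$
A *slice* is a set of sites with the same $n$. We identify functions of $(\varphi,x)$ with their Fourier coefficients and use the algebra norms $\|y\|_\gamma=\sum e^{\gamma|z|}|y(z)|$.

Let $f=Vu+g$. There are $\gamma_0,r_0,C_0>0$ such that, for $0\le\gamma\le\gamma_0$, the maps $U\mapsto f(x,U),f_u(x,U),f_{uu}(x,U)$ are holomorphic and bounded by $C_0$ on $\{\|U\|_\gamma\le r_0\}$. For $j\in\Gamma$ define
$$D_{\theta,j}(z)=|j+\pi z|^2-(\theta+n\cdot\omega)^2,\qquad D=D_{0,0}.$$
The function (1.2) solves (1.1) if $F_0(U):=DU+f(x,U)=0$. For every smooth $U$, integration by parts gives
$$\int F_0(U)\,\partial_{\varphi_i}U=0.\tag{1.3}$$
Let $\Pi$ be the orthogonal projection on the span of the $\sin\varphi_i$. We shall solve
$$F(U):=F_0(U)+\Pi U=0.\tag{1.4}$$
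By (1.3), a solution satisfies $\int U\sin\varphi_i\cdot\int U\cos\varphi_i=0$. So it solves $F_0(U)=0$ as soon as all $\int U\cos\varphi_i$ are nonzero.

The linearized operator is $F'=H(0,0)+\Pi$, where
$$H(\theta,j)=\operatorname{diag}D_{\theta,j}+W*,\qquad W=f_u(x,U).$$
Translation by $z$ carries $H(\theta,j)$ near $z$ to $H(\theta+n\cdot\omega,j+\pi z)$ near $0$. We use this covariance freely. A site is *singular* if $|D_{\theta,j}(z)|\le C_1:=100(C_0+1)$.

### 1.6 Organization of the paper

Sect. 2 selects the wave vectors and proves separation at the initial scales. Sect. 3 constructs an approximate solution. Sect. 4 inverts the linearized operator locally, up to distance $\delta^{-C}$. Sect. 5 proves and iterates the estimates in $\theta$. Sect. 6 carries out the nonlinear iteration.

**Notations.**

- $B(\ell)=\{z:|z|\le\ell\}$, and $\mathbf 1_z$ is the unit vector at $z$.
- $H_\Lambda$ is the restriction of $H$ to $\Lambda$.
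- $\|\cdot\|=\|\cdot\|_0$, and $\|\cdot\|_2$ is the $\ell^2$ norm. The same symbols denote operator norms.
- An unnumbered $C$ may change from line to line. In a power such as $N^C$ it depends only on $b$ and $d$. Other constants may also depend on the equation.
- Two large exponents $K$ and $A$, depending only on $b$ and $d$, are fixed in sect. 5. No exponent $C$ depends on them.

## 2. The good wave vectors

### 2.1 Definition and existence

Let $m$ be a large integer depending only on $d$, and put
$$R=e^{|\log\delta|^{1/2}},\qquad R_i=R^{m^i}.$$
Fixed powers of $|\log\delta|$ are $R^{o(1)}$, and fixed powers of $R$ are $\delta^{-o(1)}$.

Fix closed balls $\mathcal U_1,\dots,\mathcal U_b\subset\mathbb R^d$ of radius at most $1/10$, centered at unit vectors. If $d\ge2$, we require that no two of them meet the same ray from the origin. If $d=1$, all are centered at $1$.

**Definition.** The vectors $j_1,\dots,j_b\in\Gamma$ are *good* if for each $i$:

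(i) $j_i\in R_i\,\mathcal U_i$.

(ii) $|j_i\cdot h|\ge R_i^{1/2}$ for $h\in\Gamma$ with $0<|h|\le R_i^{1/(4d)}$.

(iii) If $d\le3$, there are no integers $l\ne l'$ with $0<|l|,|l'|\le R$ and $h,h'\in\Gamma\setminus\{0\}$ with $|h-h'|\le R$, such that
$$\big||h|^2+2l\,j_i\cdot h\big|\le R,\qquad\big||h'|^2+2l'j_i\cdot h'\big|\le R.\tag{2.1}$$

**Lemma 2.1.** *A proportion $1-o(1)$ of the lattice vectors satisfying (i) are good.*

*Proof.* There are $\asymp R_i^d$ choices of $j=j_i$. Condition (ii) involves $O(R_i^{1/4})$ vectors $h$, and each excludes $O(R_i^{d-1/2})$ choices. We also exclude the $j$ with $|j\cdot k|\le R^{-d-1}R_i|k|$ for some $k\in\Gamma$, $0<|k|\le R$. Their proportion is $O(1/R)$.

Suppose that a remaining $j$ satisfies (2.1), and put $k=h'-h$. Dividing by $l$ and $l'$ and subtracting gives
$$(1/l-1/l')|h|^2=2j\cdot k+(2h\cdot k+|k|^2)/l'+O(R).$$
If $k=0$, then $|h|^2$ and $j\cdot h$ are $O(R^3)$, contrary to (ii). So $k\ne0$, and the identity gives $|h|\le R^2R_i^{1/2}$.

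By (2.1), $|j\cdot h|\le CR^2R_i^{-1/2}|j||h|$. Comparing with the lower bound for $|j\cdot k|$, we see that the sine of the angle between $h$ and $k$ is at least $R^{-d-1}/C$. This is impossible for $d=1$.

For $d\ge2$ and given $(h,k,l,l')$, (2.1) confines $j\cdot h$ and $j\cdot k$ to intervals of length $O(R)$. So the projection of $j$ on the plane of $h$ and $k$ lies in a set of diameter $O(R^{d+2})$. This leaves at most $R^CR_i^{d-2}$ choices of $j$. There are at most $R^CR_i^{d/2}$ quadruples, and here $C$ depends only on $d$. For $d\le3$ and $m$ large, the product is $o(R_i^d)$. $\square$

From now on we fix good wave vectors.

### 2.2 Separation of the singular sites

Write
$$\omega_i=\sqrt{|j_i|^2+\nu_i},\qquad\nu_i\in\mathbb C,\quad|\nu_i-\bar V|\le|\bar V|/2.\tag{2.2}$$
Then
$$D(z)=|h|^2-\sum\nu_in_i^2+2\mathcal L(Y(z)).\tag{2.3}$$
Here $Y(z)$ has the components $Y_i=n_ih\in\Gamma$ and $Y_{ik}=n_in_k\in\mathbb Z$, $i<k$, and
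$$\mathcal L(Y)=\sum_ij_i\cdot Y_i-\sum_{i<k}G_{ik}Y_{ik},\qquad G_{ik}=\omega_i\omega_k-j_i\cdot j_k.$$

For any $Y$ with components in $\Gamma$ and $\mathbb Z$, we claim that
$$0<\max(|Y_i|,|Y_{ik}|)\le R\quad\Longrightarrow\quad|\mathcal L(Y)|\ge R^2.\tag{2.4}$$
For $d\ge2$ we have $|G_{ik}|\asymp R_iR_k$, and by (ii) a term $j_k\cdot Y_k$ with $Y_k\neq0$ has modulus between $R_k^{1/2}$ and $2RR_k$. For $d=1$ we have $|G_{ik}|\asymp R_k/R_i$ and $j_k\asymp R_k$. In both cases each term with a nonzero component of $Y$ has modulus at least $R^3$. Any two such terms differ by a factor of at least $R$. This proves (2.4).

Put $s=2b+d+2$.

**Proposition 2.2.** *Let $\nu$ be real, and let $\lambda$ be large with $\lambda=R^{o(1)}$. For every $(\theta,j)\in\mathbb R\times\Gamma$ there is $\ell\in[\lambda,\lambda^C]$ such that all singular sites in $B(\ell^s)$ lie in $B(\ell)$.*

*Proof.* Let $\ell_0=\lambda$ and $\ell_{k+1}=\ell_k^{sC'}$, with $C'$ chosen below. For some $k\le b+d+1$, the singular sites in $B(\ell_k)$ and those in $B(\ell_{k+1})$ have the same affine span. If it is empty, take $\ell=\ell_k$. Otherwise choose an affine basis $z_a$ of it among the singular sites in $B(\ell_k)$.

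Let $z\in B(\ell_{k+1})$ be singular. By Cramer's rule, $z=\sum\alpha_az_a$ with
$$\sum\alpha_a=1,\qquad|\alpha_a|\le\ell_k^C(1+|z|),\qquad q\alpha_a\in\mathbb Z,$$
for some integer $1\le q\le\ell_k^C$. For a function $\phi$ put $[\phi]=\phi(z)-\sum\alpha_a\phi(z_a)$. This vanishes when $\phi$ is affine, so
$$|[D]|=|[D_{\theta,j}]|\le\ell_k^C(1+|z|).$$
By (2.3), the lattice vector $q[Y]$ and the number $\mathcal L(q[Y])$ both have size at most $R^{o(1)}$. Hence $[Y]=0$, by (2.4). It follows that
$$|n_i||h|,\qquad|n_in_{i'}|\ \ (i\ne i'),\qquad\Big||h|^2-\sum\nu_in_i^2\Big|$$
are all at most $\ell_k^C(1+|z|)$.

By the first two bounds, all of $|n_1|,\dots,|n_b|,|h|$ except the largest are at most $\ell_k^C$. Since $|\nu_i|\ge|\bar V|/2$, the third bound then gives $|z|\le\ell_k^C$. This last exponent does not depend on $C'$. Take $C'$ equal to it, and $\ell=\ell_k^{C'}$. $\square$

## 3. Extraction of parameters

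We first record a consequence of (a). The operator $(1-\Delta)^{-1}(-\Delta+V)$ is injective and is a compact perturbation of the identity. This holds in each of the norms $\|\cdot\|_2$, $\|\cdot\|$ and $\|\cdot\|_{\gamma_0}$. The truncations of its compact part converge in norm. So there is $c_0>0$ such that, in each of these norms,
$$\big\|\big((-\Delta+V-E)_\Sigma\big)^{-1}\big\|\le C\qquad(E\in\mathbb C,\ |E|\le4c_0^2)\tag{3.1}$$
for every finite $\Sigma\subset\Gamma$ that contains a certain fixed ball around $0$.

Let $\Lambda_0=B(\sqrt R)$ and $\mathbf e=(1,\dots,1)$.

**Proposition 3.1.** *There are $\mu_0>0$ and a biholomorphic map $a(\mu)$ on $\{|\mu_i|<4\mu_0\}\subset\mathbb C^b$, both independent of $\delta$. The map is real for real $\mu$, commutes with permutations of the coordinates, and has $a(0)=\mathbf e$.*

*For small $\delta$ there is a real vector $\nu^*=\bar V\mathbf e+o(1)$ with the following property. For*
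$$\nu=\nu^*+\delta^p\mu,\qquad|\mu_i|<4\mu_0,$$
*there is $U(\mu)$, supported in $\Lambda_0$, holomorphic in $\mu$ and real for real $\mu$, such that*
$$\Big\|U-\delta\sum a_i(\mu)\cos\varphi_i\Big\|_{\gamma_0}=o(\delta),\tag{3.2}$$
$$\|F(U)\|_{\gamma_0/2}\le Ce^{-\gamma_0\sqrt R/2},\tag{3.3}$$
$$\|(F'_{\Lambda_0})^{-1}\|_\gamma\le C\delta^{-p}\qquad(\gamma=0,\gamma_0).\tag{3.4}$$

*Proof.* Let $\mathcal S=\{(\pm e_i,0)\}$. We solve $F_0=0$ on $\Lambda_0\setminus\mathcal S$ (the $P$-equations) and then on $\mathcal S$ (the $Q$-equations).

*The $P$-equations.* The operator $D+V$ preserves slices. On $\Lambda_0\setminus\mathcal S$ its inverse is bounded, uniformly for $\nu$ as in (2.2). For the slice $n=0$ this is (3.1). In the other slices, (2.4) gives $|D|\ge R^2$ except at the sites $(le_i,0)$, $|l|\ge2$. At these sites the diagonal entry satisfies $|\bar V-l^2\nu_i|\ge|\bar V|$.

Let $w=\sum(\xi_i^+e^{{\rm i}\varphi_i}+\xi_i^-e^{-{\rm i}\varphi_i})$ with small complex $\xi$. The contraction principle gives a unique small solution $U=w+U^\perp$ of the $P$-equations. It is holomorphic in $(\xi,\nu)$, and
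$$\|U^\perp\|_{\gamma_0}\le C(R^{-2}|\xi|+|\xi|^{p+1}).$$
In the slices $n=\pm e_i$, the part of $U^\perp$ that is nonlinear in $\xi$ is $O(R^{-2}|\xi|^{p+1})$.

*The $Q$-equations.* By equivariance under translations of $\varphi$, the coefficient of $F_0(U)$ at $(\pm e_i,0)$ has the form $\xi_i^\pm Q_i^\pm(I,\nu)$, where $I_k=4\xi_k^+\xi_k^-$. Identity (1.3) gives $Q_i^+=Q_i^-=:Q_i$. Hence $Q_i$ is real for real arguments.

The bounds on $U^\perp$ give, uniformly for complex $I$ near $\mathbf e$,
$$Q_i(\delta^2I,\nu)=\bar V-\nu_i+r_i(\nu)+\delta^p\big(\bar\beta\,\Omega_i(I)+o(1)\big).\tag{3.5}$$
Here $r_i=O(R^{-2})$ is holomorphic and, with $\langle\cdot\rangle$ denoting the mean in $\varphi$,
$$\Omega=\frac4{p+2}\nabla_I\Big\langle\Big(\sum\sqrt{I_k}\cos\varphi_k\Big)^{p+2}\Big\rangle .$$
The mean is a positive multiple of
$$\mathcal P(I)=\sum_{k_1+\dots+k_b=p/2+1}\frac{I^k}{(k!)^2}.$$

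By symmetry, the Hessian of $\mathcal P$ at $\mathbf e$ is scalar on $\mathbb R\mathbf e$ and on $\mathbf e^\perp$. The first eigenvalue is positive by homogeneity. The second is
$$\sum(k!)^{-2}k_1(k_1-1-k_2).$$
Fix $k_3,\dots,k_b$ and put $r=k_1+k_2$. The weights are then proportional to $\binom r{k_1}^2$. For this hypergeometric law, $k_1$ has mean $r/2$ and variance $r^2/(8r-4)$. So the mean of $k_1(k_1-1-k_2)$ is $-r(r-1)/(4r-2)$. This vanishes for $r\le1$ and is negative for $r\ge2$. The Hessian is therefore invertible.

Let $I(\mu)$ be the local inverse of $I\mapsto\bar\beta(\Omega(I)-\Omega(\mathbf e))$, and put $a_i=\sqrt{I_i(\mu)}$. Let $\nu^0$ solve $\nu_i=\bar V+r_i(\nu)$, and put $\nu^*=\nu^0+\delta^p\bar\beta\Omega(\mathbf e)$. By (3.5), the equation $Q=0$ has a holomorphic solution $I=I(\mu)+o(1)$ on a fixed polydisc. Take $\xi_i^\pm=\delta\sqrt{I_i}/2$. This gives (3.2).

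We have $\Pi U=0$. So $F(U)$ vanishes on $\Lambda_0$ and equals $f(x,U)$ outside $\Lambda_0$, which gives (3.3).

Finally, $F'_{\Lambda_0\setminus\mathcal S}$ has a bounded inverse. Its Schur complement in $F'_{\Lambda_0}$ is $\Pi$ plus the Jacobian of $\xi\mapsto(\xi_i^\pm Q_i)$. In the basis $\cos\varphi_i,\sin\varphi_i$ this matrix is block diagonal. Its blocks are $(8\xi_i^+\xi_k^+\partial_{I_k}Q_i)$ and the identity. By (3.5) its inverse is $O(\delta^{-p})$, which gives (3.4). $\square$

By (3.2), we have in the norm $\|\cdot\|_{\gamma_0}$
$$W=V+\delta^p\beta(x)\mathcal W+o(\delta^p),\qquad\mathcal W=(p+1)\Big(\sum a_i(\mu)\cos\varphi_i\Big)^p.\tag{3.6}$$

## 4. The first step – local inverses at the initial scales

### 4.1 Columns and Cartan's estimate

We work with approximate columns of the inverse rather than with Green's functions of boxes. A *column* of $H$ at $z$ is a finitely supported vector $\psi$. We attach four numbers to it:

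- its *radius*, the largest distance from $z$ to a point of its support;
- its *size*, $\|\psi\|$;
- its *error*, $\|H\psi-\mathbf 1_z\|$;
- its *$\gamma$-error*, $\sum_{z'}e^{\gamma|z'-z|}|(H\psi-\mathbf 1_z)(z')|$.

The values stated for these numbers are always upper bounds. An *$(N,\lambda)$-column* has radius $N$, size $\exp(\lambda^A)$ and error $e^{-\lambda}$.

The *elementary column* at $z$ is $\mathbf 1_z/D_{\theta,j}(z)$ if $z$ is nonsingular, and $\mathbf 1_z$ otherwise. If $\|W\|_\gamma\le C_0$, its $\gamma$-error is $1/100$ in the first case and $C$ in the second.

**Lemma 4.1.** *Let $\|W\|_{1/L}\le C_0$. A column of $H$ or $F'$ with radius $L$, size $e^L$ and error $\eta$ has $L^{-3}$-error $(1+o(1))\eta+o(1)$, as $L\to\infty$.*

*Proof.* Within distance $4L^2$ of $z$ the weight is $1+o(1)$. Beyond that distance only $W*\psi$ contributes, and it contributes $O(e^Le^{-3L})$. $\square$

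Let $\Lambda=B(L)$, and suppose that columns $\psi_z$ are given for $z\in\Lambda$. Put $Ty=\sum y(z)\psi_z$, and let $\mathcal A=1_\Lambda HT$ act on $\ell^1(\Lambda)$. If all errors are $1/2$, then $\|\mathcal A^{-1}\|\le2$. For the elementary columns, $T^{-1}=H_\Lambda+O(1)$, so
$$\|\mathcal A^{-1}\|\le1+C|\Lambda|^{1/2}\|H_\Lambda^{-1}\|_2.\tag{4.1}$$

**Lemma 4.2.** *Let $\mathcal B\subset B(L/2)$ have at most $q$ points, where $q\geq1$, and let $X\ge2$. Suppose that the $\gamma$-error of $\psi_z$ is $X$ for $z\in\mathcal B$ and $1/2$ for $z\in\Lambda\setminus\mathcal B$.*

*(a) If $\mathcal A$ is invertible, then $T\mathcal A^{-1}\mathbf 1_0$ is a column at $0$ with error $(1+X\|\mathcal A^{-1}\|)e^{-\gamma L/2}$.*

*(b) Let $H$ depend holomorphically on $\zeta\in\mathbb C^k$, $|\zeta_i|<3$, where $k\le b$. Suppose that the hypotheses hold for all $\zeta$ with the same columns, and that $\|\mathcal A(\zeta^*)^{-1}\|\le X$ at one point with $|\zeta_i^*|\le2$. Then, for $\lambda\ge1$,*
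$$\log\|\mathcal A(\zeta)^{-1}\|\le Cq\lambda^k\log X$$
*for all $\zeta\in[-1,1]^k$ outside a set of measure $Ce^{-2\lambda}$.*

*Proof.* (a) Put $y=\mathcal A^{-1}\mathbf 1_0$, $r_z=H\psi_z-\mathbf 1_z$ and $v=HTy-\mathbf 1_0$. Then $v$ vanishes on $\Lambda$, and
$$v-y=\sum y(z)r_z-\mathbf 1_0.$$
Since $v$ and $y$ have disjoint supports,
$$\|v\|_\gamma+\|y\|_\gamma\le1+\tfrac12\|y\|_\gamma+Xe^{\gamma L/2}\|y\|.$$
It remains to use $\|v\|\le e^{-\gamma L}\|v\|_\gamma$.

(b) Write $\mathcal A=I+E_0+E_1$, where $E_1$ consists of the columns of $\mathcal A-I$ indexed by $\mathcal B$. Then $\|E_0\|\le1/2$. The matrix $(I+E_0)^{-1}\mathcal A$ is block triangular. Its diagonal blocks are the identity and a matrix $S(\zeta)$ indexed by $\mathcal B$.

We have $\|S\|\le3X$ and $\|S(\zeta^*)^{-1}\|\le2X$. With $M=q\log(3X)$, this gives
$$|\det S|\le e^M,\qquad|\det S(\zeta^*)|\ge e^{-M}.$$
In one variable, Cartan's estimate [L, Lecture 11] says that a holomorphic function with these two bounds has modulus at least $e^{-C\lambda M}$ on $[-1,1]$, outside a set of measure $e^{-2\lambda}$. We apply it to the $k$ variables in turn, and conclude by Cramer's rule. $\square$

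### 4.2 A local criterion

Set
$$N=\delta^{-p-1},\qquad\tau=(\log N)^3.\tag{4.2}$$
Let $\tau\le\lambda\le\tau^{4A}$ and $j\in\Gamma$. Let $\zeta\mapsto(\theta,\mu)$ be holomorphic on the polydisc of Lemma 4.2(b) and real at $\zeta=0$. Let $H(\zeta)=H(\theta,j)$ be formed with $U(\mu)$. Take $\ell$ from Proposition 2.2 at $\zeta=0$, and put $\Lambda=B(\ell^s)$. The radius of $\Lambda$ is at most $\lambda^C=R^{o(1)}$.

**Lemma 4.3.** *Suppose that on $\Lambda$ the entries $D_{\theta,j}$ stay within $10$ of their values at $\zeta=0$. Suppose also that*
$$\|H_\Lambda(\zeta^*)^{-1}\|_2\le\delta^{-p-1}\tag{4.3}$$
*at one point with $|\zeta_i^*|\le2$. If $A$ is large, then $H(\zeta)$ has an $(N,\lambda)$-column at $0$ for all $\zeta\in[-1,1]^k$ outside a set of measure $Ce^{-2\lambda}$.*

*Proof.* Apply Lemma 4.2 with the elementary columns at $\zeta=0$, with $\mathcal B=B(\ell)$, $\gamma=\gamma_0$ and $X=\delta^{-p-2}$. Inequality (4.1) holds at $\zeta^*$, because the diagonal has changed only by $O(1)$. Outside the exceptional set we get $\log\|\mathcal A^{-1}\|\le C\ell^{s-1}$.

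By part (a), there is a column with radius $\ell^s\le\lambda^C$, size $\exp(\ell^s)$ and error $\exp(C\ell^{s-1}-\gamma_0\ell^s/2)\le e^{-\lambda}$. $\square$

To verify (4.3) we use (3.6) in the form
$$H_\Lambda=\bigoplus_n\big(S_n-\theta_n^2\big)+O(\delta^p),\qquad\theta_n=\theta+n\cdot\omega.\tag{4.4}$$
Each $S_n$ is a truncation of $-\Delta+V$ and is Hermitian. Hence
$$\|(S_n-\theta_n^2)^{-1}\|_2\le|\operatorname{Im}\theta_n^2|^{-1}.\tag{4.5}$$

### 4.3 Columns of the linearized operator

**Proposition 4.4.** *For $\mu\in[-\mu_0,\mu_0]^b$ outside a set of measure $o(1)$, the operator $F'$ has at every $z^0\in B(N^K)$ a column with radius $N$, size $\exp(\tau^A)$ and error $1/8$.*

*Proof.* If $|z^0|\le\sqrt R/2$, take $(F'_{\Lambda_0})^{-1}\mathbf 1_{z^0}$. By (3.4) its size is $C\delta^{-p}$ and its error is $C\delta^{-p}e^{-\gamma_0\sqrt R/2}$.

Now let $z^0=(n^0,h^0)$ with $|z^0|>\sqrt R/2$. We apply Lemma 4.3 with $\lambda=\tau$. By covariance we may center $\Lambda$ at $z^0$, so that $\theta_n=n\cdot\omega$. The operator $\Pi$ vanishes on vectors supported in $\Lambda$.

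We show that each $z^0$ excludes a set of $\mu$ of measure $O(e^{-2\tau})$. This suffices, since $|B(N^K)|e^{-2\tau}=o(1)$.

*Case 1: $|n_i^0|\ge RR_i$ for some $i$.* Freeze the other parameters at real values. For all slices of $\Lambda$,
$$\partial_{\mu_i}\theta_n=\pm v(1+o(1)),\qquad v:=\frac{\delta^p|n_i^0|}{2|j_i|}\ge\frac{R\delta^p}3.$$
Given $\hat\mu\in[-\mu_0,\mu_0]$, put $\mu_i=\hat\mu+r\zeta$, where
$$r=\min\Big(\mu_0,\ \frac1{v(|\theta_{n^0}(\hat\mu)|+R_b^2)}\Big).$$
On $\Lambda$ we have $|\theta_n-\theta_{n^0}|\le R_b^2/2$, so the diagonal varies by less than $10$. Take $\zeta^*={\rm i}$. There $|\operatorname{Im}\theta_n|=vr(1+o(1))$, which is $o(1)$.

If $|\operatorname{Re}\theta_n|\ge c_0$, then
$$|\operatorname{Im}\theta_n^2|\ge\min(c_0\mu_0v,R^{-C})\ge\sqrt R\,\delta^p.$$

If $|\operatorname{Re}\theta_n|<c_0$, then $S_n-\theta_n^2$ has a bounded inverse. When the slice has no singular site, this follows from a Neumann series. Otherwise it has a singular site within distance $\ell$ of $z^0$, and this site satisfies $|\pi z|\le C$. The momenta $\pi z$ of the slice then fill a ball of radius $\ell^s/2$ around $0\in\Gamma$, and (3.1) applies.

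So the direct sum in (4.4) has an inverse of norm $o(\delta^{-p})$, and (4.3) follows. To finish, cover $[-\mu_0,\mu_0]$ by finitely many intervals $(\hat\mu-r,\hat\mu+r)$ with multiplicity at most two, and use Fubini's theorem.

*Case 2: $|n_i^0|<RR_i$ for all $i$.* Put $\mu=\mu_0\zeta$, $\zeta\in\mathbb C^b$. For the slices of $\Lambda$,
$$\theta_n(\mu)^2=\theta_n(0)^2+\delta^p\sigma_n\cdot\mu+O(R^C\delta^{2p}),\qquad\sigma_n=\theta_n(0)\Big(\frac{n_i}{\omega_i(0)}\Big)_{i=1}^b.$$
In particular the diagonal varies by $o(1)$. There are three kinds of slices.

- If $n=0$, then $D\ge R/16$ on the slice.
- If $n=le_i$, then $\sigma_n=l^2e_i$.
- If $n$ has at least two nonzero components, let $n_k$ be the last one. Since $|n_i|\le2RR_i$, we have $|\theta_n(0)|\ge R_k/2$. Hence $|\sigma_n|\ge R_k/(4R_{k-1})\ge R$.

The function $\mathfrak m(\mu)=\langle\mathcal W\rangle$ is symmetric, and it is real for real $\mu$. So $\nabla\mathfrak m(0)$ is orthogonal to $v^0=(b-1,-1,\dots,-1)$. We can therefore fix a small real ball around $v^0$ and a small $\kappa>0$, both independent of $\delta$, such that for $v$ in the ball
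$$|v_i|\ge\tfrac12,\qquad\kappa|v|\le\mu_0,\qquad\sup|\beta|\cdot|\operatorname{Im}\mathfrak m({\rm i}\kappa v)|\le\kappa/4.$$
Choose $v$ in this ball with $|\sigma_n\cdot v|\ge\sqrt R$ for all slices of the third kind. This is possible because the condition excludes a set of measure $O(|\Lambda|R^{-1/2})=o(1)$. We verify (4.3) at $\mu={\rm i}\kappa v$.

Write $H_\Lambda=H^1+\mathcal E$, where
$$H^1=(D+V+\delta^p\mathfrak m\beta)_\Lambda,\qquad\mathcal E=\delta^p\big(\beta(\mathcal W-\mathfrak m)\big)_\Lambda+o(\delta^p).$$
The operator $H^1$ preserves slices. On a slice $n\ne0$ its imaginary part is definite. The modulus of this imaginary part is at least $\kappa l^2\delta^p/5$ for the second kind, and at least $\kappa\sqrt R\,\delta^p/2$ for the third. So $G=(H^1)^{-1}$ satisfies $\|G\|_2\le C\delta^{-p}$.

Let $\chi$ be the indicator of the sites $(le_i,h)\in\Lambda$ with $0<|l|\le\tau$ and $|D|\le\tau$. The bounds just given, together with $DG=I+O(1)G$ and $GD=I+G\,O(1)$, show that
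$$\|G-\chi G\chi\|_2=o(\delta^{-p}).$$
We claim that
$$\chi\,\beta(\mathcal W-\mathfrak m)\,\chi=0.\tag{4.6}$$
Granting this, we get $\|G\mathcal E\|_2=O(1)$ and $\|(G\mathcal E)^2\|_2=o(1)$. So $I+G\mathcal E$ has a bounded inverse, and (4.3) follows.

It remains to prove (4.6). The operator $\beta(\mathcal W-\mathfrak m)$ connects only different slices. Let $(le_i,h)$ and $(l'e_k,h')$ lie in the support of $\chi$ and in different slices, with $i\le k$. Then $|h|,|h'|\ge\sqrt R/4$ and $|h-h'|\le R$. By (2.3),
$$\big||h|^2+2l\,j_i\cdot h\big|\le C\tau^2,\qquad\big||h'|^2+2l'j_k\cdot h'\big|\le C\tau^2.\tag{4.7}$$
There are three possibilities.

- Suppose $i<k$. The first inequality gives $|h'|\le R_i^2$. The second then gives $|j_k\cdot h'|\le R_i^4$, contrary to (ii).
- Suppose $i=k$ and $d\le3$. Then (4.7) contradicts (iii).
- Suppose $i=k$ and $\beta$ is constant. The matrix element vanishes unless $h=h'$. In that case (4.7) gives $|1/l-1/l'|\,|h|^2\le C\tau^2$, contrary to $|h|\ge\sqrt R/4$.

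This proves (4.6) and the Proposition. $\square$

## 5. The $\theta$ estimates

### 5.1 The initial estimate

**Lemma 5.1.** *Let $N,\tau$ be as in (4.2), and let $\mu\in[-\mu_0,\mu_0]^b$, $|j|\le N^K$ and $\lambda\in\{\tau,\tau^{4A}\}$. Then $H(\theta,j)$ has an $(N,\lambda)$-column at $0$ for all real $\theta$ outside a set of measure $e^{-\lambda}$.*

*Proof.* If $|\theta|\ge2N^K$, then $B(\lambda^2)$ has no singular site, and Lemma 4.2(a) applies.

For $|\hat\theta|\le2N^K$ put $\theta=\hat\theta+r\zeta$ with $r=1/(|\hat\theta|+R_b^2)$. The diagonal varies by less than $10$ on $\Lambda$. Choose $\zeta^*\in[-1,1]+{\rm i}$ such that $|\operatorname{Re}\theta_n|\ge r/(2|\Lambda|)$ for all slices of $\Lambda$. Then
$$|\operatorname{Im}\theta_n^2|=2r|\operatorname{Re}\theta_n|\ge R^{-C}.$$
For $|\hat\theta|\le R_b^2$ this follows from the choice of $\zeta^*$. For $|\hat\theta|>R_b^2$ it follows from $|\operatorname{Re}\theta_n|\ge|\hat\theta|/3$.

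By (4.4) and (4.5), Lemma 4.3 applies. Covering $[-2N^K,2N^K]$ as before, we exclude a set of measure $CN^Ke^{-2\lambda}\le e^{-\lambda}$. $\square$

### 5.2 The inductive hypotheses

We now forget (4.2). Let $N$ be large, and assume only that
$$(\log N)^3\le\tau,\qquad\tau^{5A^2}\le N,\qquad|j_i|\le N.\tag{5.1}$$
Then $e^{\sqrt\tau}$ exceeds every fixed power of $N$. Put $\varepsilon=\exp(-\tau^{5A^2})$.

Let $\mathcal Q\subset\{|\omega|\le N\}$ be a cube of side $\rho\in[1/N,2/N]$, and let $\hat{\mathcal Q}$ be the concentric complex polydisc of radius $2\rho$. Let $E\subset\mathcal Q$ be a Borel set. Let $U(\omega)$ be a trigonometric polynomial of bounded degree, holomorphic on $\hat{\mathcal Q}$ and real for real $\omega$. We call $(\mathcal Q,E,U)$ an *$(N,\tau)$-family* if the following hold.

**(Hi)** On $\hat{\mathcal Q}$, $\|U\|_{1/N}\le r_0-1/N$ and $\|F(U)\|_{1/N}\le\varepsilon$.

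**(Hii)** For $\omega\in E$, $F'$ has at each $z\in B(N^K)$ a column with radius $N$, size $\exp(\tau^A)$ and error $1/4-1/N$.

**(Hiii)** For $\omega\in E$, $|j|\le N^K$ and $\lambda\in\{\tau,\tau^{4A}\}$, $H(\theta,j)$ has an $(N,\lambda)$-column at $0$ outside a set of $\theta$ of measure $e^{-\lambda}$.

By Cauchy's estimate, $\|\partial_\omega W\|\le CN$ on the concentric polydisc of radius $\rho$. The next scales are
$$N'=\exp(\tau^{A+1}),\qquad\tau'=N.$$
They again satisfy (5.1).

### 5.3 Diophantine $\omega$ and large momenta

Let $y_1,\dots,y_r\in\mathcal Z$, $y_a=(n_a,h_a)$, have linearly independent $\pi y_a$. Denote by $w$ the vector in the span of the $\pi y_a$ that satisfies $w\cdot\pi y_a=n_a\cdot\omega$ for all $a$. We consider the conditions
$$|n\cdot\omega|\ge L^{-C}\quad(0<|n|\le L),\qquad\big||w|-1\big|\ge L^{-C}\quad(|y_a|\le L),\tag{5.2}$$
for all integers $L\ge N$.

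**Lemma 5.2.** *For a suitable $C$, (5.2) holds for all $|\omega|\le N$ outside a set of measure $N^{-b-2}$.*

*Proof.* The first condition is standard. For the second, note that $w$ is linear in $\omega$. So each ray from the origin meets $\{|\omega|\le N:||w|-1|<\eta\}$ in a set of length $O(N\eta)$, and this set has measure $O(N^b\eta)$. Sum over the $O(L^{d(b+d)})$ choices of the $y_a$, and then over $L$. $\square$

**Lemma 5.3.** *There is $C_2=C_2(b,d)\geq1$ with the following property. Let $L\ge N$ and $|j|\ge L^{C_2}$, and let $W$ be real with $\|W\|_{1/L}\le C_0$. For every $\omega\in\mathcal Q$ there is a set $Z\subset\mathbb R$ of at most $L^C$ points such that:*

*(a) Suppose that $\omega$ satisfies (5.2), that $(\log L)^2\le\lambda\le L$, and that $\operatorname{dist}(\theta,Z)\ge e^{-2\lambda}$. Then $H(\theta,j)$ has a column at $0$ with radius $L^{C_2}$, size $e^{3\lambda}$ and error $e^{-\lambda}$. The excluded $\theta$ have measure at most $e^{-\lambda}$.*

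*(b) If $W$ is a $CN$-Lipschitz function of $\omega\in\mathcal Q$, the points of $Z$ are given by $L^C$-Lipschitz functions on $\mathcal Q$.*

*Proof.* *Step 1: an annulus without singular sites.* Put $\ell_0=\lceil L^3\rceil$ and $\ell_{k+1}=\ell_k^{C'}$. We show that, under (5.2), there is $\ell\in\{\ell_0,\dots,\ell_{d+1}\}$ such that all singular sites in $B(\ell)$ lie in $B(\ell/2)$. We choose $C'$ first, and then take $C_2$ large in terms of $C'$.

We may assume that there is a singular site $z_0=(n_0,h_0)\in B(\ell_0)$. Put $\theta_0=\theta+n_0\cdot\omega$ and $j_0=j+\pi z_0$. Then $|\theta_0|\ge|j_0|-1\ge|j|/2$. For $y=(n,h)$,
$$D_{\theta,j}(z_0+y)=D_{\theta,j}(z_0)+2\phi(y)+D(y),\qquad\phi(y)=j_0\cdot\pi y-\theta_0\,n\cdot\omega.$$
So if $z_0+y$ is singular, then
$$|2\phi(y)+D(y)|\le2C_1,\qquad|\phi(y)|\le CN^2(1+|y|)^2.\tag{5.3}$$

Let $\mathcal F_k$ be the span of the $\pi y$ for which $z_0+y\in B(\ell_k)$ is singular. For some $k\le d$ we have $\mathcal F_k=\mathcal F_{k+1}$. Choose singular sites $z_0+y_a\in B(\ell_k)$ such that the $\pi y_a$ form a basis of $\mathcal F_k$, and let $w$ be the corresponding vector.

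Let $z_0+y\in B(\ell_{k+1})$ be singular. There are integers $q\ne0$ and $q_a$, bounded by $\ell_{k+1}^C$, such that $y'=qy-\sum q_ay_a$ has $\pi y'=0$. By (5.3),
$$|\theta_0\,n'\cdot\omega|=|\phi(y')|\le\ell_{k+1}^C.$$
Since $|\theta_0|\ge L^{C_2}/2$, (5.2) forces $n'=0$, and hence $y'=0$. So $y$ is a linear combination of the $y_a$. By Cramer's rule the coefficients are at most $\ell_k^C|\pi y|$. Therefore
$$n\cdot\omega=w\cdot\pi y,\qquad|y|+|\phi(y)|\le\ell_k^C|\pi y|.$$

Next, $\phi(y_a)=(j_0-\theta_0w)\cdot\pi y_a$. So $\theta_0w$ is within $\ell_k^C$ of the projection of $j_0$ on $\mathcal F_k$. This gives $|w|\le1+\ell_k^C/|j|$, and then (5.2) gives $|w|\le1-\ell_k^{-C}$. Consequently
$$D(y)=|\pi y|^2-(w\cdot\pi y)^2\ge\ell_k^{-C}|\pi y|^2.$$
Now (5.3) yields $|y|\le\ell_k^C$, with an exponent independent of $C'$. For large $C'$ we may take $\ell=\ell_{k+1}$.

*Step 2: the set $Z$.* For each $\ell\in\{\ell_0,\dots,\ell_{d+1}\}$ consider the Hermitian matrix $H_{B(\ell)}(\theta,j)$. It is $\ge1$ for $|\theta|\le|j|/4$, and negative definite for $|\theta|\ge2|j|$. For $|\theta|\ge|j|/4$, its derivative in $|\theta|$ is at most $-|j|/3$. So each ordered eigenvalue has exactly one positive zero and one negative zero.

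Let $Z$ be the set of all these zeros. For $|\theta|\le2|j|$, the derivative of the matrix in $\omega$ is $O(|j|\ell+N)$. This proves (b).

*Step 3: the column.* Under the hypotheses of (a), $\|H_{B(\ell)}^{-1}\|_2\le e^{2\lambda}$. Use the elementary columns on the ball found in Step 1. By (4.1), $\|\mathcal A^{-1}\|\le e^{3\lambda}$. Lemma 4.2(a) with $\gamma=1/L$ gives a column with error $Ce^{3\lambda-L^2/2}\le e^{-\lambda}$. $\square$

### 5.4 Elimination of resonances

Fix an $(N,\tau)$-family, and let $\lambda\in\{\tau,\tau^{4A}\}$. Call $(\theta,j)$ *$\lambda$-regular* if $H(\theta,j)$ has a column at $0$ with radius $N^{C_2}$, size $\exp(2\lambda^A)$ and error $1/8$. Otherwise call it *$\lambda$-bad*.

If $(\theta,j)$ is bad, then the site $0$ is singular. Badness is an open condition on $(\omega,\theta)$, so the sets excluded below are Borel. If $\omega\in E$ satisfies (5.2), then (Hiii) and Lemma 5.3 with $L=N$ give, for every $j\in\Gamma$,
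$$\operatorname{meas}\{\theta:(\theta,j)\text{ is }\lambda\text{-bad}\}\le e^{-\lambda}.\tag{5.4}$$
Here we used $K\ge C_2$.

**Lemma 5.4.** *There are $C_3=C_3(b,d)$ and $E'\subset E$ with $\operatorname{meas}(E\setminus E')\le N^{-1}\operatorname{meas}\mathcal Q$, such that every $\omega\in E'$ satisfies (5.2) and the following. Let $\lambda\in\{\tau,\tau^{4A}\}$, $|j|,|j'|\le e^{2\sqrt\lambda}$ and $N^{C_3}\le|n|\le e^{2\sqrt\lambda}$. Then*

*(a) $(n\cdot\omega,j')$ is $\lambda$-regular;*

*(b) there is no real $\theta$ for which $(\theta,j)$ and $(\theta+n\cdot\omega,j')$ are both $\lambda$-bad.*

*Proof.* First remove the set of Lemma 5.2. Fix $i$, and consider those $n$ whose largest component in modulus is $n_i$. By Fubini's theorem, it suffices to show that they exclude length at most $N^{-3}$ on each segment of $\mathcal Q$ parallel to $e_i$. We work on one such segment, with variable $\omega_i$, and cover the bad points by neighbourhoods of Lipschitz graphs.

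Let $|j|<N^{C_2}$. Replace $W$ by its Taylor polynomial in $\omega_i$ of degree $\lceil N^2\rceil$. Let $\tilde H$ be the resulting matrix from $B(N)$ to $B(N^3)$. For $\psi$ supported in $B(N)$,
$$\|(H-\tilde H)\psi\|\le e^{-N^2/2}\|\psi\|.$$
Define
$$\Psi(\omega_i,\theta)=\min_\psi\Big(e^{2\lambda}\|\tilde H\psi-\mathbf 1_0\|_2^2+e^{-2\lambda^A}\|\psi\|_2^2\Big)=\big(e^{-2\lambda}+e^{2\lambda^A}\tilde H\tilde H^*\big)^{-1}(0,0).$$
This is a real rational function of degree at most $N^C$, without real poles.

If an $(N,\lambda)$-column exists, then $\Psi\le3$. If $\Psi\le3$, then $(\theta,j)$ is $\lambda$-regular, because passing from $\ell^2$ to $\ell^1$ costs only a factor $N^C$. So for $\omega\in E$, (Hiii) shows that every bad $\theta$ is within $e^{-\lambda}$ of a root of $\Psi(\omega_i,\cdot)=3$. This root has modulus at most $2N^{C_2}$.

If $\Psi\equiv3$, there are no bad points. Otherwise, fix a slope $N^{C''}$ and apply Bézout's theorem to the irreducible factors of the numerator of $\Psi-3$. Off finitely many vertical lines, the set $\{\Psi=3,\ |\theta|\le2N^{C_2}\}$ is a union of at most $N^C$ graphs $\theta=\Theta(\omega_i)$ over intervals. On each of them, either $|\partial_{\omega_i}\Theta|\le N^{C''}$ throughout or $|\partial_{\omega_i}\Theta|\ge N^{C''}$ throughout. The bound on the number of graphs does not depend on $C''$.

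A graph of the second kind lies over an interval of length at most $4N^{C_2-C''}$. We remove these intervals for all $|j|<N^{C_2}$ and both $\lambda$. For large $C''$ their total length is less than $N^{-4}$.

For $|j|\ge N^{C_2}$, Lemma 5.3 supplies the graphs directly. Thus, for the remaining $\omega$ and every $j$, the bad $\theta$ lie within $e^{-\lambda}$ of at most $N^C$ graphs with Lipschitz constant $N^C$.

A failure of (a) or (b) now implies
$$|n\cdot\omega+\Theta_1(\omega_i)-\Theta_2(\omega_i)|\le2e^{-\lambda}$$
for two such graphs, with $\Theta_1=0$ in case (a). If $C_3$ is large, the function inside the modulus is monotone with slope at least $1$ in absolute value. Summing over $n,j,j'$ and the graphs, we exclude length at most $N^Ce^{C\sqrt\lambda-\lambda}\le N^{-4}$. $\square$

We now fix $K=C_2+C_3+2$, and put $\gamma'=N^{-3C_2}$.

### 5.5 The iterative $\theta$ estimate

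**Proposition 5.5.** *Let $A$ be large and $\omega\in E'$. Let $H'$ be formed with a real $W'$ such that $\|W'\|_{\gamma'}\le C_0$ and $\|W'-W\|\le\varepsilon^{1/3}$. Let $\lambda\in\{N,N^{4A}\}$ and $j\in\Gamma$. Then $H'(\theta,j)$ has an $(N',\lambda)$-column at $0$ outside a set of $\theta$ of measure $e^{-\lambda}$.*

*Proof.* Put $L=\lambda^{3C_2}$. All powers $\lambda^C$ below are less than $e^{\sqrt\tau}$. If $|j|\ge L^{C_2}$, apply Lemma 5.3 to $W'$. So let $|j|<L^{C_2}$, and put $\gamma=L^{-3}$. Call a site $z$ *bad for $\theta$* if $(\theta+n\cdot\omega,j+\pi z)$ is $\tau$-bad for the old operator $H$.

Suppose first that $B(L^4)$ contains no site that is bad for $\theta$. The old columns have error $1/4$ for $H'$, and hence $\gamma$-error $1/2$ by Lemma 4.1. Lemma 4.2(a) then gives the required column.

The remaining $\theta$ form a subset of $[-\lambda^C,\lambda^C]$. Let $\hat\theta$ range over a maximal $1/N'$-separated subset of it, and put $\theta=\hat\theta+\zeta/N'$.

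Let $\mathcal B$ be the set of sites in $B(e^{\sqrt\tau})$ that are bad for $\hat\theta$. One of them lies in $B(L^4)$. By Lemma 5.4(b), all of them have $|n|\le L^4+N^{C_3}$. They are singular, so $|j+\pi z|\le\lambda^C$. Hence $\mathcal B\subset B(\lambda^C)$ and $|\mathcal B|\le\lambda^C$.

At $z\notin\mathcal B$ use the column given by $\tau$-regularity at $\hat\theta$. For complex $|\zeta|<3$, its error for $H'$ is at most
$$\tfrac18+\big(e^{2\sqrt\tau}/N'+\varepsilon^{1/3}\big)\exp(2\tau^A)\le\tfrac14.$$

We have $|\mathcal B|\exp(-\tau^{4A})<1/N'$. So by (5.4) there is $\zeta^*\in[-1,1]$ at which all sites of $\mathcal B$ are $\tau^{4A}$-regular. At these sites use the corresponding columns. For $H'$ they have error $1/4$ at $\zeta^*$, and error $e^N$ on the whole disc.

By Lemma 4.1, the hypotheses of Lemma 4.2(b) hold with $X=e^{2N}$ on $\Lambda=B(\lambda^{C'})$, for any large fixed $C'$. In particular $\|\mathcal A(\zeta^*)^{-1}\|\le2$. Outside a set of $\zeta$ of measure $Ce^{-2\lambda}$ we obtain $\log\|\mathcal A^{-1}\|\le\lambda^C$, with $C$ independent of $C'$.

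For large $C'$, Lemma 4.2(a) gives a column with radius $\lambda^{C'}+N^{C_2}\le N'$, size $\exp(\lambda^C)$ and error $e^{-\lambda}$. It suffices to take $A\ge C$. The excluded $\theta$ have total measure at most $\lambda^Ce^{-2\lambda}\le e^{-\lambda}$. $\square$

We now fix $A\ge2$ large enough for Lemma 4.3 and Proposition 5.5.

## 6. Proof of the Theorem

**Lemma 6.1.** *Let $(\mathcal Q,E,U)$ be an $(N,\tau)$-family with $N$ large. Divide $\mathcal Q$ into equal cubes $\mathcal Q'$ with side in $[1/N',2/N']$. Each $\mathcal Q'$ that meets $E'$ carries an $(N',\tau')$-family $(\mathcal Q',E'\cap\mathcal Q',U')$ with*
$$\|U'-U\|_{\gamma'}\le\varepsilon^{1/2}.\tag{6.1}$$

*Proof.* Let $\omega\in E'$ and $\lambda\in\{\tau,\tau^{4A}\}$. We first show:

$(*)$ At every $z\in B(e^{\sqrt\lambda})$, $F'(U)$ has a column with radius $N^{C_2}$, size $\exp(2\lambda^A)$ and error $1/4-1/N$.

For $|z|\le N^K$ this is (Hii). For $|z|>N^K$, the operator $\Pi$ vanishes on such columns. If $|n|\ge N^{C_3}$, use Lemma 5.4(a) and covariance. If $|n|<N^{C_3}$, then $|\pi z|\ge N^K/2$ and $|n\cdot\omega|\le N^{K-1}$, so $z$ is nonsingular. This proves $(*)$.

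Fix a point of $E'\cap\mathcal Q'$ and put $M=e^{\sqrt\tau}$. At this point take the columns $\psi_z$, $z\in B(M)$, given by $(*)$ with $\lambda=\tau$. Since $F'$ preserves real functions, we may arrange that $\psi_{-z}(z')=\overline{\psi_z(-z')}$. Then $Ty=\sum y(z)\psi_z$ is real when $y$ is.

As $\omega$ ranges over $\hat{\mathcal Q}'$, the errors change by at most $CNM^2\exp(2\tau^A)/N'<1/N$. By Lemma 4.1 the $\gamma'$-errors are $1/2$. So, for $y$ supported in $B(M)$ with $\|y\|_{\gamma'}\le4\varepsilon$,
$$F(U+Ty)=F(U)+y+\mathcal Ey+\mathcal N(y),\qquad\|\mathcal E\|_{\gamma'}\le\tfrac12.$$
Here $\mathcal N(0)=0$, and $\mathcal N$ has Lipschitz constant at most $C\varepsilon\exp(4\tau^A)<1/4$. Thus
$$y\mapsto-1_{B(M)}\big(F(U)+\mathcal Ey+\mathcal N(y)\big)$$
is a contraction of this ball. Its fixed point is holomorphic in $\omega$ and real for real $\omega$. Put $U'=U+Ty$. Then (6.1) holds.

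Moreover, $F(U')$ vanishes on $B(M)$ and $\|F(U')\|_{\gamma'}\le1$. Since $M$ exceeds every fixed power of $N$,
$$\|F(U')\|_{1/N'}\le e^{-\gamma'M/2}\le\exp(-N^{5A^2}).$$
Together with (6.1), this is the new (Hi).

For the new (Hii), use $(*)$ with $\lambda=\tau^{4A}$. Its range $\exp(\tau^{2A})$ exceeds $(N')^K$, and the sizes are less than $e^N$. Replacing $U$ by $U'$ changes the errors by at most
$$C\varepsilon^{1/2}\exp(2\tau^{4A^2})<1/N-1/N'.$$
The new (Hiii) is Proposition 5.5. $\square$

*Proof of the Theorem.* Take good wave vectors, and let $N,\tau$ be as in (4.2). For small $\delta$ they satisfy (5.1). Put $\mathcal O=a\big((-\mu_0,\mu_0)^b\big)$, and define $\omega(a)$ by
$$\omega_i^2=|j_i|^2+\nu_i^*+\delta^p\mu_i.$$
The map $\mu\mapsto\omega$ has constant Jacobian up to a factor $1+o(1)$. Its image is a box with sides $\asymp\delta^p/R_i$, which are much longer than $1/N$. Pave all but a proportion $o(1)$ of this box by cubes of side $1/N$.

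On each cube take $U$ from Proposition 3.1, and let $E$ be the set where the conclusion of Proposition 4.4 holds. Then (Hi) follows from (3.2) and (3.3), (Hii) holds by the choice of $E$, and (Hiii) is Lemma 5.1. So these are $(N,\tau)$-families.

Apply Lemma 6.1 repeatedly, with scales $N=N_0<N_1<\cdots$. Since $N_{k+1}\ge N_k^2$, the proportion of frequencies removed during the iteration is at most $\sum1/N_k\le2/N$. Let $\mathcal G_\delta$ be the set of $a$ for which $\omega(a)$ is never removed and lies on no boundary of a cube. Then $\operatorname{meas}(\mathcal O\setminus\mathcal G_\delta)=o(1)$. For $a\in\mathcal G_\delta$ the vector $\omega(a)$ is Diophantine, by (5.2).

By (6.1) and (5.1), the successive approximations satisfy $\|U_{k+1}-U_k\|_{C^r}\le C_r/N_k$ for every $r$. So they converge in $C^\infty$ to a real function $U_\infty$, and $F(U_\infty)=0$ by (Hi). Since $1/N=\delta^{p+1}$, (3.2) gives
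$$\Big\|U_\infty-\delta\sum a_i\cos\varphi_i\Big\|_{C^r}=o(\delta).$$
In particular $\int U_\infty\cos\varphi_i\ne0$ for all $i$. By the remark after (1.4), $F_0(U_\infty)=0$. Hence (1.2) with $U=U_\infty$ solves (1.1). $\square$
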